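# The sharp threshold and the hitting time for bounded-degree universality

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the sharp threshold for $G(n,p)$ to contain every $n$-vertex graph of maximum degree at most $\Delta$. It equals the sharp threshold for a $K_{\Delta+1}$-factor, which proves the universality conjecture for random graphs. When $\Delta+1$ divides $n$ we also determine the hitting time. The same argument proves Parczyk's universality conjecture for randomly perturbed graphs.

## 1. Introduction

Fix $\Delta\ge2$. Logarithms are natural, and "whp" means with probability tending to 1 as $n\to\infty$. Put
$$r=\Delta+1,\qquad p^*=\big((r-1)!\log n\big)^{1/\binom r2}\,n^{-2/r}.$$
An $n$-vertex graph is *$\Delta$-universal* if it contains every $n$-vertex graph of maximum degree at most $\Delta$.

The sharp threshold for a $K_r$-factor is $p^*$ [12, 14, 15, 22]. A well-known conjecture (see Ferber, Kronenberg and Luh [9] and the survey [3]) states that $G(n,p)$ is whp $\Delta$-universal when $p/p^*\to\infty$.

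### Previous results

Alon, Capalbo, Kohayakawa, Rödl, Ruciński and Szemerédi [1] proved universality for almost-spanning graphs at $p=C(\log n/n)^{1/\Delta}$. Dellamonica, Kohayakawa, Rödl and Ruciński [7] and Kim and Lee [16] extended this to spanning graphs. For $\Delta\ge3$ the exponent $1/\Delta$ was improved to $1/(\Delta-1)$ for almost-spanning graphs by Conlon, Ferber, Nenadov and Škorić [6], and to $1/(\Delta-1/2)$ for spanning graphs by Ferber and Nenadov [10].

The case $\Delta=2$ of the conjecture was proved in [9]. Frankston, Kahn, Narayanan and Park [11] proved the conjectured bound for one prescribed graph.

Two preprints of December 2026 use containers. The first [24] proves spanning universality for bounded-degree graphs down to the 2-density threshold. (The 2-density of $K_{\Delta+1}$ is $(\Delta+2)/2$, whereas the conjecture concerns its 1-density $(\Delta+1)/2$.) The second [25] proves spanning universality theorems for bounded degree and degeneracy whose bounds on $p$ carry a factor $n^{\varepsilon}$. I have seen only excerpts of these two preprints, and no result from them is used below.

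Now let $G_\alpha$ be an $n$-vertex graph of minimum degree at least $\alpha n$. Parczyk [20] conjectured that $G_\alpha\cup G(n,p)$ is whp $\Delta$-universal for $p=\omega(n^{-2/(\Delta+1)})$. He proved this for $\Delta=2$ and announced the case $\Delta=3$. Böttcher, Montgomery, Parczyk and Person [4] proved the version for one prescribed graph when $\Delta\ge5$.

### New results

**Theorem 1.** Fix $\Delta\ge2$ and $\varepsilon>0$.

(a) If $p\ge(1+\varepsilon)p^*$, then whp $G(n,p)$ is $\Delta$-universal. If $p\le(1-\varepsilon)p^*$, then whp it is not.

(b) If $r\mid n$, then whp the random graph process becomes $\Delta$-universal at the first moment when every vertex lies in a copy of $K_r$.

**Theorem 2.** For all $\Delta\ge2$ and $\alpha>0$ there is $C$ such that $G_\alpha\cup G(n,p)$ is whp $\Delta$-universal whenever $p\ge Cn^{-2/(\Delta+1)}$.

For $\alpha<1/r$ this is optimal up to the constant [2].

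Let $\mathcal F(m,\Delta,d)$ be the class of $m$-vertex graphs of maximum degree at most $\Delta$ and 1-density at most $d$. The latter means that every subgraph with $v\ge1$ vertices has at most $d(v-1)$ edges.

**Theorem 3.** Fix $\Delta\ge2$ and a real $d\ge1$. If $p\ge n^{-1/d}(\log n)^{20}$, then whp $G(n,p)$ contains every graph in $\mathcal F(n,\Delta,d)$.

The exponent $1/d$ is optimal whenever $d$ is the 1-density of a fixed graph $H$ of maximum degree at most $\Delta$, as $H$-factors show. We have not optimised the logarithmic factor. For forests the optimal factor is due to Montgomery [19].

### Method

Following McDowell and Mycroft [18], we build absorbers partly from a fixed graph and partly from random edges. In their connecting lemma, fixed edges lead away from the prescribed vertices, so that the random edges never touch those vertices. This makes the failure probability small enough for a union bound.

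Our argument has a similar feature, with the earlier exposure rounds as the fixed graph. Section 2 shows that an embedding problem fails with very small probability unless it has a cheap "cover". A cheap cover is concentrated on few vertices. We absorb these vertices into a piece of the target graph that is embedded in the fixed graph, and use new random edges only elsewhere. Embedding that piece is a smaller problem of the same kind, so we can recurse.

Several other ideas are borrowed.

- Section 2 uses the minimal fragments of Park and Pham [21], and the device of Campos and Samotij [5] of forbidding sets of unusually small conditional probability.
- The idea of combining containers with the Park–Pham argument to study universality comes from [25], and Section 2 may overlap with that work.
- The closed sets of Section 3 are in the spirit of Shelah and Spencer [23].
- The $K_r$-components are treated separately, as in [11].

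### Quoted results

We use the standard inequalities of Harris, Janson and Doob. We also use three results on clique factors, in which $r\ge3$ is fixed and $r\mid n$.

- **(F1)** [12, 15, 22] For fixed $\varepsilon>0$, whp $G(n,(1+\varepsilon)p^*)$ has a $K_r$-factor.
- **(F2)** [13] Whp the random graph process has a $K_r$-factor as soon as every vertex lies in a $K_r$.
- **(F3)** [2] For every $\alpha>0$ there is $C$ such that $G_\alpha\cup G(n,Cn^{-2/r})$ whp has a $K_r$-factor, uniformly in $G_\alpha$.

**Lopsided local lemma** [8]. Let $(E_f)$ be finitely many events, let $\sim$ be a graph on the indices, and let $x_f\in[0,1)$. Suppose that conditioning on the non-occurrence of any set of other events not adjacent to $E_f$ does not increase the probability of $E_f$. If $\Pr(E_f)\le x_f\prod_{f'\sim f}(1-x_{f'})$ for all $f$, then with positive probability no $E_f$ occurs.

## 2. A large-deviation form of the Park–Pham theorem

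Let $X$ be a finite set and let $X_p$ be its $p$-random subset. Let $\mathcal H$ be a family of subsets of $X$. A set is *$\mathcal H$-free* if it contains no member of $\mathcal H$. A *cover* of $\mathcal H$ is a family $\mathcal G$ of nonempty subsets of $X$ such that every member of $\mathcal H$ contains a member of $\mathcal G$. Write
$$w_q(\mathcal G)=\sum_{T\in\mathcal G}q^{|T|},\qquad \tau_q(\mathcal H)=\min\{w_q(\mathcal G):\mathcal G\text{ covers }\mathcal H\},$$
with $\tau_q(\mathcal H)=\infty$ if $\emptyset\in\mathcal H$.

**Theorem 4.** Let $N$ be a sufficiently large integer, let $|X|\le N$, and let $0<10^4q\log^3N\le p\le1$. Then every family $\mathcal H$ of subsets of $X$ satisfies
$$\Pr(X_p\text{ is }\mathcal H\text{-free})\le\exp\big(2\log^3N-\tau_q(\mathcal H)/21\big).$$

Put $\lambda=\log N$, $t=\lceil2\lambda^3\rceil$ and $\rho=2000q$. Let $W_1,W_2,\dots$ be independent copies of $X_\rho$, and define
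$$L_k(\mathcal H)=-\log\Pr(W_1\cup\dots\cup W_k\text{ is }\mathcal H\text{-free}).$$

**Lemma 5.** Suppose that all members of $\mathcal H$ have size at most $\ell$, where $\ell\ge1$. Suppose that $t<k\le2t$ and $L:=L_k(\mathcal H)<\infty$. Put $\ell'=\ell-\lceil\ell/\lambda\rceil$. Then $\mathcal H$ has a cover $\mathcal U\cup\mathcal H'$ such that all members of $\mathcal H'$ have size at most $\ell'$ and
$$w_q(\mathcal U)+L_{k-1}(\mathcal H')\le(1+3\lambda/t)(L+\lambda).$$

*Proof.* Here "free" means $\mathcal H$-free. Let $\mu$ be the law of $X_\rho$ and let $W'=W_2\cup\dots\cup W_k$. For $W\subseteq X$ put
$$g(W)=\Pr(W\cup W'\text{ is free}),\qquad h(W)=-\log g(W).$$
Define a probability measure by $\nu(W)=\mu(W)g(W)^{1/\lambda}/Z$, where $Z=\mathbb E_\mu g^{1/\lambda}>0$. Every set in the support of $\nu$ is free.

*Step 1: the mean of $h$.* Let $\theta=\mathrm e^{-L}/(2k)$. For each $i\le k$, the probability that $W_1\cup\dots\cup W_k$ is free and $g(W_i)<\theta$ is at most $\theta$. Hence
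$$\mu(g\ge\theta)^k\ge \mathrm e^{-L}-k\theta\ge\theta,$$
and so $Z\ge\theta^{1/\lambda+1/k}$. Jensen's inequality gives $\mathbb E_\nu h/\lambda\le\log\mathbb E_\nu g^{-1/\lambda}\le\log(1/Z)$. Thus
$$\mathbb E_\nu h\le(1+\lambda/t)\big(L+\log(2k)\big).\tag{1}$$

*Step 2: the two families.* For $W$ with $g(W)>0$, let
$$\mathcal H_W=\{T\subseteq X:\ |T|\le\ell',\ g(W\cup T)<N^{-2|T|}g(W)\}.$$
Its members are nonempty. The probability that $T\subseteq W'$ and $W\cup W'$ is free is at most $g(W\cup T)$. Therefore $W'$ is $\mathcal H_W$-free with probability at least $g(W)(1-\sum_{j\ge1}N^{-j})\ge g(W)/2$. It follows that
$$L_{k-1}(\mathcal H_W)\le h(W)+1.\tag{2}$$

Call $T$ a *fragment* of $W$ if it is inclusion-minimal such that $W\cup T$ is not free. Fragments are nonempty, are disjoint from $W$, and have size at most $\ell$. Every member of $\mathcal H$ contains a fragment.

Let $\mathcal U_W$ consist of the fragments that contain no member of $\mathcal H_W$. Then $\mathcal U_W\cup\mathcal H_W$ covers $\mathcal H$. Every $T\in\mathcal U_W$ has $|T|>\ell'$, because $g(W\cup T)=0$.

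*Step 3: the weight of $\mathcal U_W$.* For each pair $(W,T)$ with $T\in\mathcal U_W$, fix a partition $T=T'\cup R$ with $|T'|=\ell'$, and put $Y=W\cup T'$. Since $T'\notin\mathcal H_W$, we have $g(W)^{1/\lambda}\le\mathrm e^{2\ell'}g(Y)^{1/\lambda}$. Also $\mu(W)\le\rho^{-\ell'}\mu(Y)$. So
$$\nu(W)\le(\mathrm e^2/\rho)^{\ell'}\nu(Y).$$

A given pair $(Y,R)$ arises from at most $2^\ell$ pairs $(W,T)$. To see this, fix a member $S$ of $\mathcal H$ inside $Y\cup R=W\cup T$. Minimality of $T$ forces $T\subseteq S$, and $T$ determines $W=(Y\cup R)\setminus T$. Consequently
$$\mathbb E_\nu w_q(\mathcal U_W)\le2^\ell\Big(\frac{\mathrm e^2}{2000}\Big)^{\ell'}\,\mathbb E_{Y\sim\nu}\sum_Rq^{|R|},\tag{3}$$
where the sum is over sets $R$ with $1\le|R|\le\ell-\ell'$ for which $Y\cup R$ is not free.

Suppose $\ell>\lambda$. Then $\ell-\ell'\le2\ell/\lambda\le\ell/2$, so the sum has at most $N^{\ell-\ell'}\le\mathrm e^{2\ell}$ terms. The right side of (3) is then at most $(4\mathrm e^6/2000)^{\ell/2}\le1$.

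Suppose $\ell\le\lambda$. Then $\ell'=\ell-1$, and the sum equals $qb$, where $b$ is the number of $x$ for which $Y\cup\{x\}$ is not free. Since $g(Y)\le(1-\rho)^{(k-1)b}$, we have $qb\le h(Y)/(2000t)$. The factor before the expectation in (3) is at most 2.

In both cases $\mathbb E_\nu w_q(\mathcal U_W)\le1+\mathbb E_\nu h/t$. By (1) and (2), the $\nu$-mean of $w_q(\mathcal U_W)+L_{k-1}(\mathcal H_W)$ is at most
$$2+(1+1/t)(1+\lambda/t)\big(L+\log(4t)\big)\le(1+3\lambda/t)(L+\lambda).$$
Choose $W$ for which this quantity is at most its mean. ∎

*Proof of Theorem 4.* Starting from $\ell=N$, the map $\ell\mapsto\ell-\lceil\ell/\lambda\rceil$ reaches 0 after $s\le2\lambda^2$ steps. As $(t+s)\rho\le p$, the probability in the theorem is at most $\exp(-L_{t+s}(\mathcal H))$. We may assume that $L_{t+s}(\mathcal H)$ is finite.

Apply Lemma 5 with $k=t+s,\dots,t+1$, each time to the family $\mathcal H'$ from the preceding step. The last family $\mathcal H'$ is empty, so the families $\mathcal U$ together cover $\mathcal H$. Their total weight is at most
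$$(1+3\lambda/t)^s\big(L_{t+s}(\mathcal H)+s\lambda\big)\le\mathrm e^3\big(L_{t+s}(\mathcal H)+2\lambda^3\big).$$
Since $\mathrm e^3<21$, the theorem follows. ∎

## 3. Composite embeddings

Throughout Sections 3 and 4, $n$ is large in terms of $\Delta$ and $d$, $V=[n]$, and $1\le m\le n$. The integer $K$ satisfies
$$K\ge\log n,\qquad(\log K)^2\ge2\log\Delta\cdot\log(n/m).\tag{4}$$
The *density* of a family $\mathcal S\subseteq\binom{V'}y$ is $|\mathcal S|/\binom{|V'|}y$. Our aim is the following theorem.

**Theorem 6.** Let $K^{18}n^{-1/d}\le p\le1$. Each of the following holds with probability at least $1-\mathrm e^{-K^2}$.

(a) If $m=n$, then $G(n,p)$ contains every $F\in\mathcal F(n,\Delta,d)$.

(b) If $m\le n/2$ and $\mathcal S\subseteq\binom Vm$ is a fixed family of density at least $1/2$, then every $F\in\mathcal F(m,\Delta,d)$ has a copy in $G(n,p)$ whose vertex set belongs to $\mathcal S$.

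Part (a) with $K=\lceil\log n\rceil$ gives Theorem 3.

Put $b_i=\lfloor m/K^{3i}\rfloor$, and let $k$ be the least index with $b_k=0$. Then $1\le k\le\log n$ and $b_{i+1}=\lfloor b_i/K^3\rfloor$.

Let $F\in\mathcal F(m,\Delta,d)$ and $A\subseteq V(F)$. Write $e(A)=e(F[A])$, and let $\partial A$ be the set of vertices of $A$ with a neighbour outside $A$. Call $A$ *closed* if every $S\subseteq V(F)\setminus A$ satisfies
$$n^{-|S|}\le\mathrm e^{|S|}\,n^{-(e(A\cup S)-e(A))/d}.\tag{5}$$
The empty set is closed.

Every set $A'$ lies in a closed set of size at most $(1+\log n)|A'|$. To see this, choose $A\supseteq A'$ minimising
$$\gamma(A)=(1+1/\log n)|A|-e(A)/d.$$
The inequality $\gamma(A\cup S)\ge\gamma(A)$ is exactly (5). The size bound follows from $|A|/\log n\le\gamma(A)\le\gamma(A')\le(1+1/\log n)|A'|$.

**Lemma 7.** Every $F\in\mathcal F(m,\Delta,d)$ has sets $V(F)=A_0\supseteq A_1\supseteq\dots\supseteq A_k=\emptyset$ and $R_i\subseteq A_i\setminus A_{i+1}$ with the following properties for $0\le i<k$.

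1. $|A_i|\le K^2b_i$ and $|A_{i+1}|\le b_i/K$. Also $R_0=\emptyset$, and $|R_i|=5b_i$ for $i\ge1$.
2. $\partial A_i$ is disjoint from $A_{i+1}\cup R_i$.
3. $A_{i+1}$ is closed.
4. Let $C$ be a connected subgraph of $F$ with $j$ vertices in $R_i$. If $j\ge2$ or $C$ meets $A_{i+1}$, then $(n/b_i)^j\le K^{e(C)}$.

*Proof.* We construct the sets for $i=k-1,\dots,1$ in turn. The case $i=0$ is then immediate. By induction, $|A_{i+1}|\le K^2b_{i+1}\le b_i/K$.

Let $a=\lceil\log(n/b_i)/\log K\rceil$. As $b_i\ge m/(2K^{3i})$, we have $a\le\log(n/m)/\log K+3i+2$. By (4), a ball of radius $2a$ in $F$ has at most $\Delta^{2a+1}\le K\Delta^{6i+5}$ vertices. Moreover $6b_iK\Delta^{6i+5}<m$, since $K$ is large and $i\ge1$. So we can greedily choose a set $R_i$ of $5b_i$ vertices at distance more than $2a$ from each other and from $A_{i+1}$.

Let $A_i$ be a closed set containing $A_{i+1}\cup R_i$ and all their neighbours. We can take $|A_i|\le(1+\log n)(\Delta+1)\cdot6b_i\le K^2b_i$.

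In property 4, each vertex of $R_i$ in $C$ starts a path of length $a$ in $C$. These paths are disjoint, so $e(C)\ge ja$. Finally $K^a\ge n/b_i$. ∎

Fix such sets for every $F$. We identify a nonempty set $T$ of pairs from $V$ with the graph it spans. Thus $|T|$ is its number of edges, and it has no isolated vertices. For nonempty $U\subseteq V$ define
$$\omega_U(T)=(K^4n^{-1/d})^{|T|}\,(n/|U|)^{|V(T)\cap U|}.$$

**Lemma 8.** Let $F\in\mathcal F(m,\Delta,d)$ and $0\le i<k$. Let $\mathcal G$ be a family of nonempty sets of pairs with
$$\sum_{T\in\mathcal G}2^{|T|}\omega_U(T)\le b_i/K^3.\tag{6}$$
Then there is $D'\subseteq V$ with $|D'|\le b_{i+1}$ for which the following holds.

Let $\psi:A_{i+1}\to V$ be an injection with $\psi(\partial A_{i+1})\cap D'=\emptyset$. Let $P$ and $Q$ be disjoint subsets of $V\setminus(D'\cup\operatorname{im}\psi)$ such that

- $Q\subseteq U$ and $|Q|\ge|U|/2$;
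- $P=\emptyset$ or $b_i/2\le|P|\le|R_i|$;
- $|P|+|Q|\ge|A_i\setminus A_{i+1}|$.

Then $\psi$ extends to an injection $\phi:A_i\to\operatorname{im}\psi\cup P\cup Q$ such that $P\subseteq\phi(R_i)$ and the image of $J:=E(F[A_i])\setminus E(F[A_{i+1}])$ is $\mathcal G$-free.

*Proof.* Write $b=b_i$, $A=A_{i+1}$ and $\omega=\omega_U$. Let $D'$ be the set of vertices $x$ with
$$\sum_{T\in\mathcal G:\,x\in V(T)}\omega(T)>1.$$
Since $|V(T)|\le2^{|T|}$, (6) gives $|D'|\le b_{i+1}$.

Choose $R\subseteq R_i$ with $|R|=|P|$, and put $O=A_i\setminus(A\cup R)$. Extend $\psi$ to $\phi$ by a uniform random bijection $R\to P$ and an independent uniform random injection $O\to Q$.

*Bad events.* Only those $T\in\mathcal G$ with $V(T)\subseteq\operatorname{im}\psi\cup P\cup Q$ matter. A *placement* of such a $T$ is an injection $f:V(T)\to A_i$ that

- maps the edges of $T$ into $J$;
- agrees with $\psi^{-1}$ on $V(T)\cap\operatorname{im}\psi$;
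- maps $V(T)\cap P$ into $R$ and $V(T)\cap Q$ into $O$.

We regard $T$ as part of the data of $f$. Let $E_f$ be the event that $\phi(f(x))=x$ for all $x\in V(T)\cap(P\cup Q)$. We say that $E_f$ *involves* these vertices $x$ and their images $f(x)$. It suffices to avoid all the events $E_f$.

Let $s=|V(T)\cap(P\cup Q)|$ and $j=|V(T)\cap P|$. No edge of $J$ lies inside $A$, so $s\ge1$. Set $x_f=2^s\Pr(E_f)$. The falling factorial bound $(u)_v\ge(u/\mathrm e)^v$ gives
$$x_f\le(4\mathrm e)^sb^{-j}|U|^{-(s-j)}\le(n/|U|)^{|V(T)\cap U|}\cdot(4\mathrm e/n)^s(n/b)^j.$$

*Summing over placements.* The factor $(4\mathrm e/n)^s(n/b)^j$ is a product over the components of $T$. Call a component *anchored* if it meets $\operatorname{im}\psi$. Consider a component with $a$ edges, and note that $(4\mathrm e^2)^2<900$.

- If it is anchored, then (5) and Lemma 7(4) bound its factor by $(900Kn^{-1/d})^a$. It can be placed in at most $\Delta^a$ ways.
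- If it is not anchored, it has at least $1+a/d$ vertices, provided it can be placed at all. By Lemma 7(4), its power of $n/b$ is at most $(n/b)K^a$. So its factor is at most $b^{-1}(900Kn^{-1/d})^a$. It can be placed in at most $|A_i|\Delta^a\le K^2b\Delta^a$ ways, and in at most $\Delta^a$ ways if the image of one vertex is specified.

With $\eta=900\Delta/K$, it follows that
$$\sum_{f\text{ placing }T}x_f\le\eta^{|T|}\omega(T).\tag{7}$$

*Local sums.* We claim that, for every vertex, the sum of $x_f$ over the events involving it is at most $1/4$.

For $x\in P\cup Q$ this follows from (7), because $x\notin D'$.

Now let $z\in R\cup O$. First consider placements in which $f^{-1}(z)$ lies in a component that is not anchored. There are at most $2|T|$ choices for $f^{-1}(z)$, and specifying it saves a factor of at least $b$ in (7). By (6), these placements contribute at most
$$b^{-1}\sum_T2|T|\,\eta^{|T|}\omega(T)\le\eta.$$

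If instead the component is anchored, then $T$ contains $\psi(y)$ for some $y\in A$ within distance $|T|$ of $z$. This $y$ is incident with an edge of $J$. Hence $y\in\partial A$, and so $\psi(y)\notin D'$. For $|T|=a$ there are at most $\Delta^{a+1}$ choices of $y$. By (7), these placements contribute at most $\sum_{a\ge1}\Delta^{a+1}\eta^a$. Since $K$ is large, the claim follows.

*The local lemma.* Join two events if they involve a common vertex, of $F$ or of $V$. Since $E_f$ involves $2s$ vertices,
$$\prod_{f'\sim f}(1-x_{f'})\ge(3/4)^{2s}\ge2^{-s}.$$
This is the required numerical condition.

We check the correlation condition by the usual switching argument [8, 17]. Write $E_f$ as the event that $\phi$ extends a partial map $\chi$. Let $\mathcal N$ be the event that none of a given set of events non-adjacent to $E_f$ occurs. Let $\chi'$ be any possible restriction of $\phi$ to the domain of $\chi$.

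Choose a permutation $\pi$ of $V$ that preserves $P$ and $Q$, satisfies $\pi\chi=\chi'$, and fixes everything outside $\operatorname{im}\chi\cup\operatorname{im}\chi'$. Suppose $\phi$ extends $\chi$ and $z\notin\operatorname{dom}\chi$. Then $\pi\phi(z)$ either equals $\phi(z)$ or lies in $\operatorname{im}\chi$. Hence $\phi\mapsto\pi\phi$ injects $E_f\cap\mathcal N$ into $\{\phi\supseteq\chi'\}\cap\mathcal N$. Summing over $\chi'$ gives $\Pr(E_f\cap\mathcal N)\le\Pr(E_f)\Pr(\mathcal N)$.

The lopsided local lemma now completes the proof. ∎

## 4. Proof of Theorem 6

Let $q=K^{13}n^{-1/d}$. Let $G_0,\dots,G_{k-1}$ be independent copies of $G(n,K^{17}n^{-1/d})$. Put $\Gamma_i=G_i\cup\dots\cup G_{k-1}$, with $\Gamma_k$ empty. As $k\le K$, we may assume that $\Gamma_0\subseteq G(n,p)$. Set $c_0=0$ and $c_i=b_i$ for $i\ge1$.

Both parts are proved by downward induction on $i$. At level $i$ we fix $\Gamma_{i+1}$ and regard $\Gamma_i=\Gamma_{i+1}\cup G_i$ as a randomly perturbed graph.

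### One round

An *instance* consists of a graph $F\in\mathcal F(m,\Delta,d)$ and a set $\Phi$ of injections $A_i\to V$. It is *solved* if some $\phi\in\Phi$ embeds $F[A_i]$ in $\Gamma_i$.

Call the instance *robust* if, for every family $\mathcal G$ of nonempty sets of pairs with $w_q(\mathcal G)\le K^4b_i$, there is $\phi\in\Phi$ for which $\phi(E(F[A_i]))\setminus E(\Gamma_{i+1})$ is $\mathcal G$-free.

For a robust instance, the family
$$\mathcal H=\{\phi(E(F[A_i]))\setminus E(\Gamma_{i+1}):\phi\in\Phi\}$$
has $\tau_q(\mathcal H)>K^4b_i$. By Theorem 4 with $N=n^2$, the instance is unsolved with probability at most $\exp(16K^3-K^4b_i/21)$.

In each application below, the event that an instance is solved is determined by the isomorphism type of $(F[A_i],\partial A_i)$ and by at most two subsets of $V$ of size at most $b_i$. Since $|A_i|\le K^2b_i$, there are only $\exp(O_\Delta(K^3b_i))$ such events. A union bound gives:

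$(\ast)$ *If all the instances considered are robust, then with probability at least $1-\mathrm e^{-K^3}$ over $G_i$ they are all solved.*

### Part (a)

Call $\Gamma_i$ *good* if, for every $F$ and every $B\subseteq V$ with $|B|=c_i$, there is an embedding $\phi$ of $F[A_i]$ in $\Gamma_i$ with
$$B\subseteq\phi(A_i\setminus\partial A_i).\tag{8}$$
The graph $\Gamma_k$ is good, and we need $\Gamma_0$ to be good.

Suppose that $\Gamma_{i+1}$ is good. Fix $F$ and $B$, and let $\Phi$ consist of the injections satisfying (8). We show that this instance is robust.

Let $w_q(\mathcal G)\le K^4b_i$. With $U=V$, the left side of (6) is at most $2K^{-9}w_q(\mathcal G)\le b_i/K^3$. Take $D'$ from Lemma 8.

Apply the goodness of $\Gamma_{i+1}$ to a set of size $b_{i+1}$ containing $D'$. This gives an embedding $\psi$ of $F[A_{i+1}]$ in $\Gamma_{i+1}$ with $D'\subseteq\psi(A_{i+1}\setminus\partial A_{i+1})$. Put
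$$P=B\setminus\operatorname{im}\psi,\qquad Q=V\setminus(B\cup\operatorname{im}\psi).$$
The sets $P$, $Q$ and $\psi(\partial A_{i+1})$ all avoid $D'$. By Lemma 7(1) we have $|Q|\ge n/2$, and either $P=\emptyset$ or $b_i/2\le|P|\le b_i$. Also $|P|+|Q|=n-|A_{i+1}|$.

So Lemma 8 gives an extension $\phi$ with $B\subseteq\phi(A_{i+1}\cup R_i)$. By Lemma 7(2) it satisfies (8). It maps $F[A_{i+1}]$ into $\Gamma_{i+1}$, and it maps the other edges of $F[A_i]$ to a $\mathcal G$-free set. Thus the instance is robust.

By $(\ast)$, the graph $\Gamma_0$ is good with probability at least $1-k\mathrm e^{-K^3}\ge1-\mathrm e^{-K^2}$. ∎

### Part (b)

Put $y_i(F)=|A_i|-c_i\ge0$ and $\beta_i=1/2-i/(4K)$. An *$i$-target* is a triple $(V',y,\mathcal S)$ in which $V'\subseteq V$, $y\ge0$, $|V'|-y=n-m$, and $\mathcal S\subseteq\binom{V'}y$ has density at least $\beta_i$. Note that $|V'|\ge n/2$.

We say that $\Gamma_i$ *serves* this target if the following holds. For every $F$ with $y_i(F)=y$, every $B\subseteq V\setminus V'$ with $|B|=c_i$, and every $D\subseteq V$ with $|D|\le c_i$, there is an embedding $\phi$ of $F[A_i]$ in $\Gamma_i$ with
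$$\operatorname{im}\phi=B\cup Y\text{ for some }Y\in\mathcal S,\qquad\phi(\partial A_i)\cap D=\emptyset.\tag{9}$$

Let $\varepsilon_i$ be the maximum, over all $i$-targets, of the probability that $\Gamma_i$ does not serve the target. Then $\varepsilon_k=0$. We will prove that
$$\varepsilon_i\le2n\,\varepsilon_{i+1}+\mathrm e^{-K^3}.\tag{10}$$
This gives $\varepsilon_0\le(3n)^k\mathrm e^{-K^3}\le\mathrm e^{-K^2}$. Part (b) follows by considering the 0-target $(V,m,\mathcal S)$.

Fix an $i$-target. For $1\le u\le y$ and $U\in\binom{V'}u$, let
$$\mathcal S_U=\{Y\setminus U:U\subseteq Y\in\mathcal S\}\subseteq\binom{V'\setminus U}{y-u}.$$
The average density of $\mathcal S_U$ equals the density of $\mathcal S$. So for at least a $1/(4K)$ fraction of the $u$-sets $U$, the triple $(V'\setminus U,y-u,\mathcal S_U)$ is an $(i+1)$-target. Call $U$ *useful* if, in addition, $\Gamma_{i+1}$ serves that target.

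By Markov's inequality, with probability at least $1-2n\varepsilon_{i+1}$ the useful sets form at least a $1/(8K)$ fraction of the $u$-sets, for every $u$. Fix such a $\Gamma_{i+1}$. By $(\ast)$, to prove (10) it remains to show that each instance defined by (9) is robust.

Fix $F$, $B$, $D$ and $\mathcal G$ with $w_q(\mathcal G)\le K^4b_i$. Let
$$u=y_i(F)-y_{i+1}(F)=|A_i\setminus A_{i+1}|-c_i+c_{i+1}.$$
By Lemma 7(1), $u\ge4b_i$ if $i\ge1$, and $u\ge m-m/K$ if $i=0$. In both cases $1\le u\le y$ and $u\ge2(c_i+c_{i+1})$.

For a uniform $U\in\binom{V'}u$ we have
$$\mathbb E\,(n/u)^{|V(T)\cap U|}\le\sum_{S\subseteq V(T)}(n/u)^{|S|}(2u/n)^{|S|}=3^{|V(T)|}\le9^{|T|}.$$
So the left side of (6) has mean at most $18K^{-9}w_q(\mathcal G)\le18K^{-5}b_i$. For some useful $U$ it is therefore at most $144K^{-4}b_i$, and (6) holds. Fix this $U$ and take $D'$ from Lemma 8.

Choose $B'\subseteq B\cup U$ of size $c_{i+1}=b_{i+1}$ containing $D'\cap(B\cup U)$. Since $U$ is useful, there is an embedding $\psi$ of $F[A_{i+1}]$ in $\Gamma_{i+1}$ such that $\operatorname{im}\psi=B'\cup Y'$ with $Y'\in\mathcal S_U$, and $\psi(\partial A_{i+1})\cap D'=\emptyset$. Put
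$$P=\big(B\cup(U\cap D)\big)\setminus B',\qquad Q=U\setminus(D\cup B').$$

The set $P\cup Q=(B\cup U)\setminus B'$ avoids $D'\cup\operatorname{im}\psi$ and has exactly $|A_i\setminus A_{i+1}|$ elements. Also $|Q|\ge u/2$. If $i=0$ then $P=\emptyset$, and otherwise $b_i/2\le|P|\le2b_i$. So Lemma 8 applies.

The resulting extension $\phi$ has image $B\cup U\cup Y'$, and $U\cup Y'\in\mathcal S$. By Lemma 7(2) it maps $\partial A_i$ into $Q$, which avoids $D$. Thus $\phi$ satisfies (9). As in part (a), its edges outside $\Gamma_{i+1}$ form a $\mathcal G$-free set, so the instance is robust. ∎

## 5. From clique factors to universality

Set $\kappa=r^{-3}$, $\delta=r^{-5}$ and $p_0=n^{-2/r-\delta}$. Let $M$ be the largest integer with $M\le n^{1-\kappa}$ and $M\equiv n\pmod r$. We will use the identity
$$n^{r-j}\,(n^{-2/r})^{\binom r2-\binom j2}=n^{-(j-1)(r-j)/r}.\tag{11}$$

**Proposition 9.** Let $\Gamma$ be a random graph on $[n]$ with any distribution, and let $U$ be an independent uniform $M$-subset of $[n]$. Suppose that $\Gamma-U$ whp has a $K_r$-factor. Then the union of $\Gamma$ with an independent $G(n,2p_0)$ is whp $\Delta$-universal.

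*Proof.* It suffices to add to $\Gamma$ two independent copies $G'$ and $G''$ of $G(n,p_0)$.

In an $n$-vertex graph of maximum degree at most $\Delta$, every $K_r$ is a component. Removing these components leaves a $K_r$-free graph $F$ on $m\equiv n\pmod r$ vertices. For a subgraph of $F$ with $v\ge2$ vertices and $e$ edges,
$$\frac e{v-1}\le\begin{cases}(r-1)/2&\text{if }v<r,\\ r/2-1/(r-1)&\text{if }v=r,\\ (r^2-1)/(2r)&\text{if }v>r.\end{cases}$$
Thus $F\in\mathcal F(m,\Delta,d)$ with $d=(r^2-1)/(2r)$. Since $1/d\ge2/r+2/r^3$ and $d\ge1$,
$$(1-\kappa)/d>2/r+\delta.\tag{12}$$

*Case $m\ge M$.* Whp $\Gamma$ contains $(n-M)/r$ disjoint copies of $K_r$. For each $m\ge M$ with $m\equiv n\pmod r$, fix $(n-m)/r$ of them, and let $V_m$ be the set of the $m$ remaining vertices.

By (12), Theorem 6(a) applies to $G''[V_m]$ with $K=\lceil\log m\rceil$. The failure probabilities sum to $o(1)$. So whp $G''[V_m]$ contains all of $\mathcal F(m,\Delta,d)$, for every such $m$.

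*Case $m<M$.* Let $t=\lfloor M/r\rfloor$. The expected number of copies of $K_r$ in $G'$ is $\Theta(n^{1-\delta\binom r2})$, which is $\omega(M)$. By (11), the expected number of intersecting pairs of distinct copies is of smaller order. By Chebyshev's and Markov's inequalities, whp $G'$ has $t$ disjoint copies of $K_r$.

Let $(C_1,\dots,C_t)$ be the vertex sets of a uniformly chosen sequence of $t$ disjoint copies. If there is none, choose a uniform sequence of disjoint $r$-sets instead. By symmetry, $(C_1,\dots,C_t)$ is a uniform sequence of disjoint $r$-sets, independent of $(\Gamma,G'')$. Add $M-rt$ further random vertices to its union to obtain a uniform $M$-set $U$.

The variables
$$Z_j=\Pr(\Gamma-U\text{ has no }K_r\text{-factor}\mid\Gamma,C_1,\dots,C_j),\qquad0\le j\le t,$$
form a nonnegative martingale of mean $o(1)$. By Doob's maximal inequality, whp $Z_j\le1/2$ for all $j$.

Put $V^j=[n]\setminus(C_1\cup\dots\cup C_j)$. Under the conditioning in $Z_j$, the set $U\cap V^j$ is a uniform $(M-rj)$-subset of $V^j$. So the family
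$$\mathcal S_j=\Big\{Y\in\binom{V^j}{M-rj}:\Gamma[V^j\setminus Y]\text{ has a }K_r\text{-factor}\Big\}$$
has density $1-Z_j\ge1/2$.

These families are independent of $G''$. For each $j$ with $M-rj\ge1$, apply Theorem 6(b) to $G''[V^j]$ and $\mathcal S_j$, with $K=\lceil\exp((\log n)^{2/3})\rceil$. This $K$ satisfies (4) and is $n^{o(1)}$, so the condition on $p_0$ follows from (12). The failure probabilities sum to $o(1)$.

Hence whp, for all $j$, every $F\in\mathcal F(M-rj,\Delta,d)$ has a copy in $G''$ on some set $Y\in\mathcal S_j$. If $M-rj=0$ this holds trivially. That copy, the cliques $C_1,\dots,C_j$, and a $K_r$-factor of $\Gamma[V^j\setminus Y]$ together form the required spanning graph. ∎

## 6. Proofs of Theorems 1 and 2

**Proof of Theorem 2.** Let $\Gamma=G_\alpha\cup G(n,p/2)$. For every $M$-set $U$, the graph $G_\alpha-U$ has minimum degree at least $\alpha n/2$. If $C$ is large, then (F3) shows that $\Gamma-U$ whp has a $K_r$-factor. Since $2p_0\le p/2$, Proposition 9 applies. ∎

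For Theorem 1 we need a standard estimate. Call a vertex *uncovered* if it lies in no $K_r$. For fixed $a>0$, put $p(a)=a^{1/\binom r2}p^*$.

Let $S$ be a set of one or two vertices. The expected number of copies of $K_r$ in $G(n,p(a))$ that meet $S$ is $a|S|\log n+o(1)$. By (11), the expected number of pairs of distinct such copies sharing an edge is $o(1)$. The inequalities of Harris and Janson therefore give
$$\Pr(\text{all vertices of }S\text{ are uncovered})=(1+o(1))\,n^{-a|S|}.\tag{13}$$
The same holds after deleting a fixed set of boundedly many other vertices.

By (13), if $a>1$ then whp no vertex is uncovered. If $a<1$, then by Chebyshev's inequality whp $(1+o(1))n^{1-a}$ vertices are uncovered.

**Proof of Theorem 1(a).** A $\Delta$-universal graph contains $\lfloor n/r\rfloor$ disjoint copies of $K_r$, so it has fewer than $r$ uncovered vertices. This proves the lower bound.

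For the upper bound, take $\Gamma=G(n,(1+\varepsilon/2)p^*)$. Since $M=o(n)$, (F1) shows that $\Gamma-U$ whp has a $K_r$-factor. As $p_0=o(p^*)$, Proposition 9 applies. ∎

**Proof of Theorem 1(b).** Give the edges of $K_n$ independent uniform labels in $[0,1]$. Let $H_s$ consist of the edges with label at most $s$, and let $\sigma$ be the first time at which $H_s$ has no uncovered vertex. Let $G^*$ be an independent $G(n,2p_0)$.

List the edges of $G^*$ in random order, followed by all other edges in order of their labels. By symmetry this ordering is uniform, so it defines the random graph process.

Put $a=1-\delta/3$, $s_-=p(a)$ and $s_+=p(2)$. Whp $s_-<\sigma\le s_+$.

*Step 1: whp $G^*\cup H_\sigma$ is the first graph of the process with no uncovered vertex.*

Suppose that this fails and that $s_-<\sigma\le s_+$. Then some vertex $v$ is uncovered in $H_{s_-}$, but lies in a $K_r$ of $G^*\cup H_{s_+}$ that uses an edge of $G^*$.

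For fixed $v$, these two events have probabilities $O(n^{-a})$ and $O(n^{-\delta}\log n)$. They are monotone in opposite directions. By Harris's inequality and a union bound, such a vertex exists with probability $O(n^{1-a-\delta}\log n)=o(1)$.

*Step 2: for an independent uniform $M$-set $U$, whp $H_\sigma-U$ has a $K_r$-factor.*

Let $h=2r^3$. Call $v$ *poor* if $H_{s_-}$ does not contain $h$ copies of $K_r$ that pairwise intersect exactly in $v$.

If $v$ is poor, a maximal family of such copies has fewer than $h$ members, and $v$ is uncovered once their other vertices are deleted. The presence of these copies and this last event depend on disjoint sets of edges. By (13), $v$ is therefore poor with probability $O(n^{-a}\log^hn)$. So whp at most $n^\delta$ vertices are poor.

Fix labels for which this holds and $\sigma>s_-$, and then choose $U$.

- For each poor vertex fix one $K_r$ of $H_\sigma$ containing it. The set $U$ meets one of these cliques with probability $O(n^{\delta-\kappa})=o(1)$.
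- For any other vertex $v$, the set $U\setminus\{v\}$ meets all of its $h$ cliques with probability at most $(rM/n)^h=O(n^{-2})$.

So whp $H_\sigma-U$ has no uncovered vertex. Now $(H_s-U)_s$ is a random graph process on $n-M$ vertices, and $r\mid n-M$. By (F2), whp $H_\sigma-U$ has a $K_r$-factor.

Proposition 9 with $\Gamma=H_\sigma$ shows that $G^*\cup H_\sigma$ is whp $\Delta$-universal. By Step 1, every earlier graph of the process has an uncovered vertex. Since $r\mid n$, no such graph is $\Delta$-universal. ∎

## References

1. N. Alon, M. Capalbo, Y. Kohayakawa, V. Rödl, A. Ruciński, E. Szemerédi, Universality and tolerance, *Proc. FOCS* (2000).
2. J. Balogh, A. Treglown, A. Z. Wagner, Tilings in randomly perturbed dense graphs, *Combin. Probab. Comput.* 28 (2019).
3. J. Böttcher, Large-scale structures in random graphs, *Surveys in Combinatorics 2017*; arXiv:1702.02648.
4. J. Böttcher, R. Montgomery, O. Parczyk, Y. Person, Embedding spanning bounded degree graphs in randomly perturbed graphs, *Mathematika* 66 (2020); arXiv:1802.04603.
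5. M. Campos, W. Samotij, Towards an optimal hypergraph container lemma, arXiv preprint (2024).
6. D. Conlon, A. Ferber, R. Nenadov, N. Škorić, Almost-spanning universality in random graphs, *Random Structures Algorithms* 50 (2017); arXiv:1503.05612.
7. D. Dellamonica, Y. Kohayakawa, V. Rödl, A. Ruciński, An improved upper bound on the density of universal random graphs, *Random Structures Algorithms* 46 (2015).
8. P. Erdős, J. Spencer, Lopsided Lovász local lemma and Latin transversals, *Discrete Appl. Math.* 30 (1991).
9. A. Ferber, G. Kronenberg, K. Luh, Optimal threshold for a random graph to be 2-universal, *Trans. Amer. Math. Soc.* 372 (2019); arXiv:1612.06026.
10. A. Ferber, R. Nenadov, Spanning universality in random graphs, *Random Structures Algorithms* 53 (2018); arXiv:1707.07914.
11. K. Frankston, J. Kahn, B. Narayanan, J. Park, Thresholds versus fractional expectation-thresholds, *Ann. of Math.* 194 (2021).
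12. A. Heckel, Random triangles in random graphs, *Random Structures Algorithms* 59 (2021); arXiv:1802.08472.
13. A. Heckel, M. Kaufmann, N. Müller, M. Pasch, The hitting time of clique factors, *Random Structures Algorithms* 65 (2024); arXiv:2302.08340.
14. A. Johansson, J. Kahn, V. Vu, Factors in random graphs, *Random Structures Algorithms* 33 (2008).
15. J. Kahn, Asymptotics for Shamir's problem, *Adv. Math.* 422 (2023); arXiv:1909.06834.
16. J. H. Kim, S. J. Lee, Universality of random graphs for graphs of maximum degree two, *SIAM J. Discrete Math.* 28 (2014).
17. L. Lu, L. Székely, Using Lovász local lemma in the space of random injections, *Electron. J. Combin.* 14 (2007).
18. A. McDowell, R. Mycroft, Hamilton $\ell$-cycles in randomly perturbed hypergraphs, *Electron. J. Combin.* 25 (2018).
19. R. Montgomery, Spanning trees in random graphs, *Adv. Math.* 356 (2019).
20. O. Parczyk, 2-universality in randomly perturbed graphs, *European J. Combin.* 87 (2020); arXiv:1902.01823.
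21. J. Park, H. T. Pham, A proof of the Kahn–Kalai conjecture, *J. Amer. Math. Soc.* 37 (2024).
22. O. Riordan, Random cliques in random graphs and sharp thresholds for $F$-factors, *Random Structures Algorithms* 61 (2022); arXiv:1802.01948.
23. S. Shelah, J. Spencer, Zero-one laws for sparse random graphs, *J. Amer. Math. Soc.* 1 (1988).
24. *Universality in random graphs via containers*, arXiv:2612.11595 (2026).
25. *Containers meets Park–Pham*, arXiv:2612.07914 (2026).
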